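\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\tot}{\sigma_{\mathrm{tot}}}

\begin{document}

\title{Closure operators and a polynomial lower bound\\ for secret sharing on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A secret sharing scheme for a graph gives a share to each vertex, so that the two ends of any edge can recover the secret while an independent set learns nothing about it. For graphs on $n$ vertices, the best lower bound on the size of the shares has been of order $\log n$ since the 1990s, and it was open whether every graph has a scheme with shares of size $n^{o(1)}$. We answer this question in the negative. To a bipartite graph with ordered edges we associate a network whose sources are shares. One condition on the closure operator of this network forces the total size of the shares to be at least the number of edges times the size of the secret. The condition holds for every incidence graph of points and lines in the real plane. We obtain explicit graphs for which every scheme, linear or not, has information ratio $\Omega(n^{1/3})$ and total information ratio $\Omega(n^{4/3})$. The bounds hold for secrets of any length and tolerate constant errors in recovery and privacy. We also show that Stinson's upper bound for maximum degree $\Delta$ is attained on $O(\Delta^3)$ vertices, and we give polynomial lower bounds for graphs of large girth and for very dense graphs.
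\end{abstract}

\section{Introduction} \label{sec:intro}

Secret sharing \cite{Sha79} distributes a secret among $n$ parties so that only certain coalitions can recover it. Its cost is measured by the information ratio, which is the size of the largest share divided by the size of the secret. When all minimal authorised coalitions are pairs, they form the edges of a graph. Brickell and Davenport \cite{BD91} showed that a connected graph has an ideal scheme exactly when it is complete multipartite, and Capocelli et al.\ \cite{CDGV93} used entropy inequalities to show that the path on four vertices requires ratio $3/2$. In the other direction, the ratio is at most $(\Delta+1)/2$ for maximum degree $\Delta$ \cite{Sti94}, and it is $O(n/\log n)$ for every graph \cite{EP97}.

Lower bounds have stayed far below this. Van Dijk \cite{vD95} and Blundo et al.\ \cite{BDDV97} constructed graphs with ratio $\Omega(\log n)$. Csirmaz \cite{Csi07,Csi15} gave bounds of the same order for the average share, and found the ratio $d/2$ of the $d$-dimensional cube. To our knowledge, no superlogarithmic bound was known for any family of graphs; see \cite{Bei23} for an account of the problem. More is known in two neighbouring settings. For \emph{linear} schemes, Beimel, G\'al and Paterson \cite{BGP97} proved a total share size of $\Omega(n^{3/2})$, using graphs without $4$-cycles. For $r$-uniform \emph{hypergraphs} with $3\le r\le\log n$, Beimel \cite{Bei23} proved a total share size of $\Omega(n^{2-1/(r-1)}/r)$ for all schemes, building on \cite{Csi97}; this expression is trivial at $r=2$.

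The bound for linear schemes is no guide to the general case, because nonlinear schemes can be much shorter. If privacy is required only for non-adjacent pairs, then every graph has a scheme for one bit with shares of size $n^{o(1)}$ \cite{LVW17}. With full privacy, the same is true of almost all graphs \cite{BF20}. It was therefore conceivable that $n^{o(1)}$ suffices for all graphs.

We rule this out by an entropy argument, which we state in terms of Gadouleau's closure operator of a digraph \cite{Gad13}. In that work, network codes and ideal secret sharing schemes are both tuples of partitions, and the closure of a set of nodes records what their messages determine. In this language, our argument runs a network code on the shares of a scheme which is far from ideal. The closure operator then certifies that certain messages of the network reveal nothing about the secret. Our results are the following.
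\begin{itemize}
\item We define separating orders on the edges of a bipartite graph by a closure condition. If such an order exists, then the total information ratio is at least the number of edges (Theorem \ref{th:closure}).

\item Every incidence graph of points and lines in the real plane has a separating order (Theorem \ref{th:plane}). So does an explicit $k$-regular graph on $2k^3$ vertices, whose information ratio therefore lies between $k/2$ and $(k+1)/2$ (Theorem \ref{th:main}). This raises the lower bound for graphs from $\Omega(\log n)$ to $\Omega(n^{1/3})$, and the bound on the total from $\Omega(n\log n)$ to $\Omega(n^{4/3})$.

\item The value $(\Delta+1)/2$ is attained by a graph with $4(\Delta-1)^3$ vertices, whereas the graphs in \cite{BDDV97} have size exponential in $\Delta$. We also obtain polynomial bounds for graphs of any fixed girth and for very dense graphs.
\end{itemize}

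Section \ref{sec:preliminaries} fixes the notation. Section \ref{sec:closure} builds the network and proves the general bound. Section \ref{sec:main} applies it to incidence graphs, and Section \ref{sec:further} collects further consequences and the limits of the method.

\section{Preliminaries} \label{sec:preliminaries}

\subsection{Partitions and their entropy}

We identify a random variable on a finite probability space with the partition into its level sets. Given a tuple $f=(f_v)$ of partitions and a set $X$ of indices, $f_X$ is the common refinement of the $f_v$ for $v\in X$, and $H(X)$ is its Shannon entropy. In particular $f_\emptyset$ has one part. We do not distinguish $v$ from $\{v\}$, and commas denote unions. We write
\[
H(X\mid Z)=H(X,Z)-H(Z),\qquad I(X;Y\mid Z)=H(X\mid Z)-H(X\mid Y,Z).
\]
Both quantities are nonnegative, and the second is symmetric in $X$ and $Y$. If $f_{Z'}$ refines $f_Z$, then $H(X\mid Z')\le H(X\mid Z)$. No other property of entropy is needed for the lower bounds.

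\subsection{The closure operator of a digraph}

Let $D$ be a digraph, possibly with loops, and let $v^-$ denote the in-neighbourhood of $v$. The closure $\cl_D(X)$ of a set of vertices is obtained from $X$ by repeatedly adding any vertex whose in-neighbours are all present \cite{Gad13}. It is monotone in $X$. A vertex with a loop belongs to $\cl_D(X)$ only if it belongs to $X$.

Suppose that $f$ assigns a partition to each vertex and that $f_{v^-}$ refines $f_v$ for all $v$. Adding a vertex as above does not change the common refinement, so
\begin{equation} \label{eq:coding}
f_X=f_{\cl_D(X)}\quad\text{for all } X.
\end{equation}
Following \cite{Gad13}, we call such an $f$ a \emph{coding function} for $\cl_D$. Unlike \cite{Gad13}, we do not limit the number of parts.

\subsection{Secret sharing on graphs}

\begin{definition}
Let $G$ be a graph and $\varepsilon\ge0$. An \emph{$\varepsilon$-scheme} for $G$ consists of a partition $f_s$ (the secret) with $H(s)>0$ and a partition $f_v$ (the share) for each vertex $v$, such that
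\begin{align*}
H(s\mid u,v)&\le\varepsilon H(s) &&\text{for every edge } uv,\\
H(s\mid X)&\ge(1-\varepsilon)H(s) &&\text{for every independent set } X.
\end{align*}
It is \emph{perfect} if $\varepsilon=0$. The \emph{information ratio} $\sigma(G)$ and the \emph{total information ratio} $\tot(G)$ are the infima, over all perfect schemes, of $\max_v H(v)/H(s)$ and $\sum_v H(v)/H(s)$ respectively.
\end{definition}

A share of $b$ bits has entropy at most $b$, so lower bounds on entropy are lower bounds on length. Statistical schemes are covered too. Suppose that the secret is a uniform bit, that each edge errs with probability at most $1/20$, and that the two possible views of each independent set are at statistical distance at most $1/20$. Then $H(s\mid u,v)<0.29$ for edges by Fano's inequality, and $H(s\mid X)\ge0.95$ for independent sets. This is an $\varepsilon$-scheme with $\varepsilon=0.29$.

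We write a bipartite graph as $G=(P,L,E)$ and call the vertices in $P$ \emph{points} and those in $L$ \emph{lines}, even when there is no geometry. The set of points adjacent to a line $\ell$ is $N(\ell)$. The following upper bounds come from the usual decomposition into stars \cite{Sti94}.

\begin{proposition} \label{prop:stars}
If $G=(P,L,E)$ has maximum degree $\Delta$, then $\tot(G)\le|E|+\min\{|P|,|L|\}$ and $\sigma(G)\le(\Delta+1)/2$.
\end{proposition}

\begin{IEEEproof}
To share a uniform bit $s$, give each point $p$ an independent uniform bit $r_p$, and give $s\oplus r_p$ to each line adjacent to $p$. An independent set sees at most one of $r_p$ and $s\oplus r_p$ for each $p$, so the scheme is perfect. It uses $|E|+|P|$ bits. Exchanging points and lines gives a scheme with $|E|+|L|$ bits. Running the two schemes independently shares two bits, and gives $d+1$ bits to a vertex of degree $d$.
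\end{IEEEproof}

\section{Closure operators and secret sharing on graphs} \label{sec:closure}

\subsection{The network of an ordered graph}

Let $G=(P,L,E)$ be bipartite and fix a total order on $E$. For an edge $e=p\ell$, let
\begin{itemize}
\item $\alpha(e)$ be the edge just before $e$ among the edges at $p$;
\item $\beta(e)$ be the edge just before $e$ among the edges at $\ell$;
\item $\gamma(e)$ be the point of the edge $\beta(e)$.
\end{itemize}
Each of these is the empty set when there is no such edge.

\begin{definition} \label{def:separating}
The \emph{network} of the ordered graph $G$ is the digraph $D$ on $P\cup E$ with
\[
p^-=\{p\}\quad(p\in P),\qquad e^-=\alpha(e)\cup\beta(e)\cup\gamma(e)\quad(e\in E).
\]
The order is \emph{separating} if
\begin{equation} \label{eq:separating}
\alpha(e)\subseteq\cl_D\big(P\setminus N(\ell)\big)\quad\text{for every edge } e=p\ell.
\end{equation}
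\end{definition}

The points are the sources of this network and the edges are its intermediate nodes. One can think of the edges as meetings, held in the given order. At each meeting, a point and a line pool all that they have heard so far, and the line then also takes away the share of the point. Condition (\ref{eq:separating}) says that whatever $p$ has heard before meeting $\ell$ is determined by the shares of points not adjacent to $\ell$.

The condition can be read off the graph. A walk in $G$ is \emph{increasing} if its edges strictly increase. A \emph{detour} for an edge $p_0\ell$ is an increasing walk
\[
p_0\,\ell_1\,p_1\,\cdots\,\ell_t\,p_t\,\ell\qquad\text{with } t\ge1.
\]
Nothing is assumed about the position of $p_0\ell$ itself in the order.

\begin{lemma} \label{lem:detour}
An order is separating if and only if no edge has a detour.
\end{lemma}

\begin{IEEEproof}
For $e=p\ell$, let $W(e)$ be the set of starting points of the increasing walks $p_0\ell_1p_1\cdots\ell_tp_t$ with $t\ge1$, $p_t=p$ and last edge at most $e$. We first prove that $e\in\cl_D(W(e))$, by induction along the order.

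If $\alpha(e)$ exists, then $W(\alpha(e))\subseteq W(e)$ by definition. Suppose that $\beta(e)=p'\ell$ exists. The walk $p'\ell p$ shows that $\gamma(e)=p'\in W(e)$. Now take a walk witnessing $p_0\in W(\beta(e))$. If its last edge is smaller than $\beta(e)$, append $\beta(e)$ and $e$. If its last edge is $\beta(e)$, replace that edge by $e$. In both cases $p_0\in W(e)$, so $W(\beta(e))\subseteq W(e)$. By induction, $e^-\subseteq\cl_D(W(e))$, and hence $e\in\cl_D(W(e))$.

Assume that no edge has a detour, and let $e=p\ell$ be such that $\alpha(e)$ exists. If some $p_0\in N(\ell)$ belonged to $W(\alpha(e))$, appending $e$ to the witnessing walk would give a detour for $p_0\ell$. Thus $W(\alpha(e))\subseteq P\setminus N(\ell)$, and (\ref{eq:separating}) follows.

Conversely, let $p_0\ell_1\cdots p_t\ell$ be a detour for $p_0\ell$. In $D$ there is an arc from $p_0$ to the edge following $p_0\ell_1$ at $\ell_1$. Moving forward through the edges at $\ell_1,p_1,\ldots,\ell_t,p_t$ in turn, we get a directed path from $p_0$ to $\alpha(p_t\ell)$. The vertex $p_0$ is not in $\cl_D(P\setminus N(\ell))$, and an element of $E$ enters this closure only after all its in-neighbours. Hence the whole path lies outside the closure, and (\ref{eq:separating}) fails for $p_t\ell$.
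\end{IEEEproof}

In particular, a separating order remains separating on any subgraph.

\begin{example} \label{ex:cube}
Order the edges of the $d$-dimensional cube by the coordinate that they flip, breaking ties arbitrarily. An increasing walk flips distinct coordinates, so the ends of such a walk of length at least three are not adjacent. The order is therefore separating.
\end{example}

\subsection{The closure bound}

\begin{theorem} \label{th:closure}
If $G=(P,L,E)$ has a separating order, then every $\varepsilon$-scheme for $G$ satisfies
\[
\sum_{v\in P\cup L}H(v)\ \ge\ (1-3\varepsilon)\,|E|\,H(s).
\]
In particular, $\tot(G)\ge|E|$.
\end{theorem}

The proof combines two standard tools \cite{CDGV93,Csi97}: an inequality which gains $H(s)$ from the access structure, and telescoping along a chain. The network allows the chains at all points and all lines to telescope simultaneously.

\begin{IEEEproof}
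Extend the scheme to $E$ by setting $f_e:=f_{e^-}$, in increasing order of $e$. On $P\cup E$ this is a coding function for $\cl_D$. Write $h(X\mid Z):=H(X\mid Z,s)$ and $h(X):=H(X\mid s)$.

\emph{Step 1: each edge gains one secret.} Let $e=p\ell$ and $\alpha=\alpha(e)$. By (\ref{eq:coding}) and (\ref{eq:separating}), $f_{P\setminus N(\ell)}$ refines $f_\alpha$. Hence $f_P$ refines $f_{\alpha\cup p}$, and $f_{(P\setminus N(\ell))\cup\ell}$ refines $f_{\alpha\cup\ell}$. The sets $P$ and $(P\setminus N(\ell))\cup\ell$ are independent in $G$, while $p\ell$ is an edge. Therefore
\[
H(s\mid\alpha,p)\ge(1-\varepsilon)H(s),\quad
H(s\mid\alpha,\ell)\ge(1-\varepsilon)H(s),\quad
H(s\mid\alpha,p,\ell)\le\varepsilon H(s).
\]
Expanding into joint entropies gives the identity
\[
I(p;\ell\mid\alpha,s)=I(p;\ell\mid\alpha)+H(s\mid\alpha,p)+H(s\mid\alpha,\ell)-H(s\mid\alpha,p,\ell)-H(s\mid\alpha).
\]
Since $I(p;\ell\mid\alpha)\ge0$ and $H(s\mid\alpha)\le H(s)$, we obtain
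\begin{equation} \label{eq:gain}
I(p;\ell\mid\alpha(e),s)\ge(1-3\varepsilon)H(s).
\end{equation}

\emph{Step 2: the gain is split between the two ends.} Define
\[
A(e):=h(p\mid\alpha(e))-h(p\mid e),\qquad
B(e):=h(\ell\mid\beta(e),\gamma(e))-h(\ell\mid e,p).
\]
Then
\begin{align}
I(p;\ell\mid\alpha,s)&=h(p\mid\alpha)-h(p\mid\alpha,\ell)\nonumber\\
&\le h(p\mid\alpha)-h(p\mid e,\ell)\nonumber\\
&=A(e)+I(p;\ell\mid e,s)\nonumber\\
&=A(e)+h(\ell\mid e)-h(\ell\mid e,p)\nonumber\\
&\le A(e)+B(e). \label{eq:split}
\end{align}
The first inequality holds because $f_e$ refines $f_\alpha$, and the second because $f_e$ refines $f_{\beta(e)\cup\gamma(e)}$.

\emph{Step 3: both sums telescope.} Let $e_1<\cdots<e_d$ be the edges at a non-isolated point $p$. Then $\alpha(e_1)=\emptyset$ and $\alpha(e_{i+1})=e_i$, so
\begin{equation} \label{eq:point}
\sum_{i=1}^dA(e_i)=h(p)-h(p\mid e_d)\le H(p).
\end{equation}
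Let $e_1<\cdots<e_d$ be the edges at a non-isolated line $\ell$, with $e_i=p_i\ell$. Then $\beta(e_1)=\gamma(e_1)=\emptyset$, $\beta(e_{i+1})=e_i$ and $\gamma(e_{i+1})=p_i$, so
\begin{equation} \label{eq:line}
\sum_{i=1}^dB(e_i)=h(\ell)-h(\ell\mid e_d,p_d)\le H(\ell).
\end{equation}
Summing (\ref{eq:gain}) and (\ref{eq:split}) over all edges and applying (\ref{eq:point}) and (\ref{eq:line}) proves the theorem.
\end{IEEEproof}

With Example \ref{ex:cube}, this recovers the lower bound $d/2$ for the cube \cite{Csi15}. To go further we need much denser graphs without detours.

\section{Main results} \label{sec:main}

\subsection{Points and lines in the plane}

In the plane, detours are excluded by convexity. Convexity plays a similar role in lower bounds for distance preservers \cite{CE06,BHT23} and in the study of ordered graphs with forbidden cycles \cite{PT06}.

\begin{theorem} \label{th:plane}
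Let $G=(P,L,E)$ be the incidence graph of finitely many points and lines in $\mathbb{R}^2$. Then $G$ has a separating order, and
\[
|E|\ \le\ \tot(G)\ \le\ |E|+\min\{|P|,|L|\}.
\]
\end{theorem}

\begin{IEEEproof}
Rotate the plane so that no line is vertical. Order the edges by the slope of the line, then by the abscissa of the point, breaking the remaining ties arbitrarily. The edges at a point are then in strictly increasing order of slope, and the edges at a line are in strictly increasing order of abscissa.

Suppose that $p_0\ell_1p_1\cdots\ell_tp_t\ell$ is a detour for the edge $p_0\ell$. Write $p_i=(x_i,y_i)$, and let $a_i$ and $a$ be the slopes of $\ell_i$ and $\ell$. Since the walk is increasing,
\begin{equation} \label{eq:monotone}
x_0<x_1<\cdots<x_t,\qquad a_1<\cdots<a_t<a.
\end{equation}
We have $y_i-y_{i-1}=a_i(x_i-x_{i-1})$ for each $i$. As $p_0$ and $p_t$ both lie on $\ell$, we also have $y_t-y_0=a(x_t-x_0)$. Hence
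\begin{equation} \label{eq:area}
\sum_{i=1}^t(a-a_i)(x_i-x_{i-1})=0.
\end{equation}
This is impossible, since every term is positive. The order is separating by Lemma \ref{lem:detour}, and the bounds follow from Theorem \ref{th:closure} and Proposition \ref{prop:stars}.
\end{IEEEproof}

\subsection{Regular graphs with polynomial information ratio}

Elekes's grid \cite{Ele02} is a standard configuration with many incidences. We wrap it around a cylinder to make its incidence graph regular.

\begin{definition}
For integers $k\ge1$ and $m>(k-1)^2$, the graph $G_{k,m}$ has as points the pairs $(x,y)$ and as lines the pairs $[a,b]$, where $x,a\in\{0,\ldots,k-1\}$ and $y,b\in\mathbb{Z}_m$. The point $(x,y)$ is adjacent to the line $[a,b]$ if
\[
y\equiv ax+b\pmod m.
\]
We write $G_k:=G_{k,k^2}$.
\end{definition}

The graph $G_{k,m}$ is $k$-regular, with $2km$ vertices and $k^2m$ edges.

\begin{theorem} \label{th:main}
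The graph $G_{k,m}$ has a separating order, and
\[
\frac k2\ \le\ \sigma(G_{k,m})\ \le\ \frac{k+1}2 .
\]
In every $\varepsilon$-scheme for $G_{k,m}$, the average entropy of a share is at least $(1-3\varepsilon)\frac k2H(s)$. Consequently, for every $n\ge2$ there is an explicit bipartite graph $G$ on $n$ vertices with
\[
\sigma(G)\ge\tfrac12\big\lfloor(n/2)^{1/3}\big\rfloor
\qquad\text{and}\qquad
\tot(G)\ge\big\lfloor(n/2)^{1/3}\big\rfloor^4 .
\]
\end{theorem}

\begin{IEEEproof}
Order the edges by $a$, then by $x$, breaking ties arbitrarily. The edges at a point have distinct values of $a$, and the edges at a line have distinct values of $x$. As in the proof of Theorem \ref{th:plane}, a detour would give integers in $\{0,\ldots,k-1\}$ which satisfy (\ref{eq:monotone}), and which satisfy (\ref{eq:area}) modulo $m$. However,
\[
1\ \le\ \sum_{i=1}^t(a-a_i)(x_i-x_{i-1})\ \le\ (k-1)(x_t-x_0)\ \le\ (k-1)^2\ <\ m.
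\]
So there is no detour, and the order is separating by Lemma \ref{lem:detour}. The lower bounds follow from Theorem \ref{th:closure}, since there are $k/2$ times as many edges as vertices. The upper bound is Proposition \ref{prop:stars}.

For the last statement, let $k=\lfloor(n/2)^{1/3}\rfloor$. The graph $G_k$ has $2k^3\le n$ vertices and $k^4$ edges, and we add $n-2k^3$ isolated vertices.
\end{IEEEproof}

\begin{example}
Let $q$ be a prime and $k=\lceil\sqrt q\,\rceil$. Then $G_{k,q}$ is an induced subgraph of the incidence graph of the projective plane over $\mathbb{F}_q$. A scheme restricts to any induced subgraph, so this incidence graph has information ratio at least $\sqrt q/2$.
\end{example}

\section{Further consequences} \label{sec:further}

\subsection{Attaining Stinson's bound}

Let $G^+$ be obtained from $G$ by attaching a new leaf to every vertex. Such leaves are a known way of gaining one more secret per vertex \cite{vD95,Csi15}, and here they make the bound exact.

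\begin{theorem} \label{th:stinson}
For every $\Delta\ge2$, the graph $G_{\Delta-1}^+$ has $4(\Delta-1)^3$ vertices, maximum degree $\Delta$, and information ratio exactly $(\Delta+1)/2$.
\end{theorem}

\begin{IEEEproof}
Let $k=\Delta-1$ and $G_k=(P,L,E)$. The leaf attached to $\ell\in L$ is a new point $p_\ell$, and the leaf attached to $p\in P$ is a new line $\ell_p$. Put the edges $p_\ell\ell$ first, then the edges of $E$ in a separating order, and the edges $p\ell_p$ last.

We check that there is no detour. An increasing walk repeats no edge, so a leaf can only be an end of it. A detour for an edge of $E$ would thus lie in $G_k$. A detour $p_\ell\,\ell\,p_1\cdots p_t\,\ell$ has $t\ge2$, and deleting its first two edges leaves a detour for $p_1\ell$ in $G_k$. A detour $p\,\ell_1\cdots\ell_t\,p\,\ell_p$ has $t\ge2$, and deleting its last two edges leaves a detour for $p\ell_t$ in $G_k$. Hence the order on $G_k^+$ is separating.

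Take a perfect scheme for $G_k^+$, and use the notation in the proof of Theorem \ref{th:closure}. There are three kinds of edges.
\begin{itemize}
\item If $e\in E$, then $H(s)\le A(e)+B(e)$ by (\ref{eq:gain}) and (\ref{eq:split}).
\item If $e=p_\ell\ell$, then $e^-=\emptyset$. So $A(e)=0$ and $H(s)\le B(e)$.
\item If $e=p\ell_p$, then $\alpha(e)$ is the last edge $e_p$ of $E$ at $p$. By (\ref{eq:gain}), $H(s)\le h(p\mid e_p)$.
\end{itemize}
Add all these inequalities. The terms $A(e)$ for the edges of $E$ at $p$ sum to $h(p)-h(p\mid e_p)$, and the terms $B(e)$ at $\ell\in L$ sum to at most $H(\ell)$. Therefore
\[
\big(|E|+|P|+|L|\big)H(s)\ \le\ \sum_{v\in P\cup L}H(v).
\]
Some share thus has entropy at least $(k/2+1)H(s)=\frac{\Delta+1}{2}H(s)$. Proposition \ref{prop:stars} gives the matching upper bound.
\end{IEEEproof}

\subsection{Graphs of large girth and very dense graphs}

Csirmaz and Ligeti \cite{CL19} showed that large girth does not keep the information ratio bounded. In fact the ratio can be polynomial.

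\begin{corollary}
For every fixed $g\ge3$, there are arbitrarily large graphs $G$ with no cycle of length at most $g$ and with $\sigma(G)=\Omega(n^{1/(3g)})$, where $n$ is the number of vertices.
\end{corollary}

\begin{IEEEproof}
Let $n=2k^3$, and keep each edge of $G_k$ independently with probability $\theta=k^{1/g-1}$. The expected number of remaining edges is $nk^{1/g}/2$. For $j\le g$, the expected number of remaining $j$-cycles is at most $nk^{j-1}\theta^j\le n$. Deleting an edge from each of these cycles, we find a subgraph of girth greater than $g$ with at least $n(k^{1/g}/2-g)$ edges. It inherits a separating order, so Theorem \ref{th:closure} applies.
\end{IEEEproof}

Beimel, Farr\`as and Mintz \cite{BFM16} studied graphs with at most $n^{1+\eta}$ non-edges. They proved lower bounds on the total share size of order $n\log n$ for general schemes and $n^{1+\eta/2}$ for linear schemes.

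\begin{corollary}
For every fixed $0<\eta\le1$ and all large $n$, there is a graph $G$ with $n$ vertices, at most $n^{1+\eta}$ non-edges, and $\tot(G)=\Omega(n^{1+\eta/3})$.
\end{corollary}

\begin{IEEEproof}
Let $k=\lfloor(n^\eta/2)^{1/3}\rfloor$. Place $t=\lfloor n/(2k^3)\rfloor$ disjoint copies of $G_k$ on the $n$ vertices, and join any two vertices which do not lie in the same copy. There are at most $t(2k^3)^2/2\le n^{1+\eta}$ non-edges. Each copy is an induced subgraph, so $\tot(G)\ge tk^4=\Omega(nk)$ by Theorem \ref{th:main}.
\end{IEEEproof}

\subsection{Privacy for pairs and privacy for coalitions}

The cost of $G_{k,m}$ is due to large independent sets. Let $m$ be a prime with $(k-1)^2<m\le2k^2$, let the secret be uniform in $\mathbb{F}_m$, and draw a uniform polynomial $F(X,Y)$ of degree at most one over $\mathbb{F}_m$. Give the value $F(x,y)$ to the point $(x,y)$, and give the polynomial $s+F(X,aX+b)$ to the line $[a,b]$. An adjacent pair recovers $s$. The points together learn nothing, and neither do the lines together. A non-adjacent point and line learn nothing either, because the values of $F$ at three non-collinear points are independent and uniform.

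This familiar scheme has information ratio $2$. By Theorem \ref{th:main}, extending its privacy to all independent sets costs a factor $\Omega(n^{1/3})$, whatever scheme is used. In the terminology of \cite{ABNP20}, fully robust conditional disclosure of secrets between two servers is polynomially more expensive than ordinary conditional disclosure.

\subsection{Limits of the method}

The worst-case information ratio of an $n$-vertex graph now lies between $\Omega(n^{1/3})$ and $O(n/\log n)$. We do not determine its exponent. By the Szemer\'edi--Trotter theorem \cite{ST83}, the graphs in Theorem \ref{th:plane} have $O(n^{4/3})$ edges, so real configurations cannot improve on the exponent $1/3$ for the average share.

More generally, a graph with a separating order has $O(n^{3/2})$ edges. Indeed, suppose that $p'\ell<p\ell$ and $p'\ell'<p\ell'$ for two distinct lines, where $p\ell<p\ell'$ without loss of generality. Then $p'\,\ell\,p\,\ell'$ is a detour for $p'\ell'$. Each ordered pair of points therefore occurs on at most one line, which gives $\sum_\ell\binom{|N(\ell)|}{2}\le|P|^2$ and hence the claim. A family with separating orders and $n^{3/2-o(1)}$ edges would bring the bound for general schemes up to the exponent of \cite{BGP97} for linear ones. We do not know whether such a family exists.

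\end{document}
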